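\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\fo}{{\mathfrak o}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\ve}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{\bf Smooth non-analytic interfaces always scatter in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A penetrable medium in $\R^n$ with analytic refractive index is shown to scatter every incoming wave, at every wavenumber, if its boundary has one point where it is infinitely smooth but not analytic. The incoming wave and the contrast may vanish at that point to any order. Likewise, an analytic source always radiates if the boundary of its support has such a point. As consequences we obtain local uniqueness from a single far-field pattern and a characterization of the smooth domains which have non-scattering energies. The proofs rest on a new regularity theorem: a smooth hypersurface on which a solution of a second order analytic elliptic equation $\cL w=f$ has zero Cauchy data is analytic, provided only that $f\not\equiv0$. The classical theorem of Kinderlehrer and Nirenberg requires $f\neq0$ at the point.

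\vspace{.2in}\noindent{\bf Keywords}: Non-scattering energy; non-radiating source; degenerate free boundary; analyticity; inverse medium scattering; uniqueness.
\end{abstract}

\section{Introduction and main results}

Let $D\subset\R^n$, $n\ge2$, be a bounded open set with connected exterior $D^e:=\R^n\setminus\overline D$, occupied by a penetrable medium or by an acoustic source. A wavenumber is a \emph{non-scattering energy} of the medium if some incoming wave produces no far field, and a source without far field is \emph{non-radiating}. Corners and edges exclude non-scattering energies, whatever the incoming wave \cite{BPS,EH,PSV}. Li, Hu and Yang \cite{LHY} proved the same for piecewise analytic planar curves having a \emph{weakly singular point}, that is, a jump in a derivative of some finite order. They asked what happens when the boundary is infinitely smooth and merely fails to be analytic. We answer this question in every dimension.

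We write $x=(x',x_n)$, denote the origin by $O$, and let $B_r\subset\R^n$ and $B'_r\subset\R^{n-1}$ be the balls of radius $r$ centred at the origin. ``Analytic'' means real-analytic, and functions may take complex values.

\begin{definition}\label{def}
The point $O\in\partial D$ is a weakly singular point of infinite order if, after a rotation,
$D\cap B_\epsilon=\{x\in B_\epsilon: x_n>\varphi(x')\}$ for some $\epsilon>0$, where $\varphi$ is of class $C^\infty$ and is not analytic in any neighborhood of $0$.
\end{definition}

No piecewise structure is assumed. The set where $\varphi$ fails to be analytic is arbitrary, and the Taylor series of $\varphi$ may converge or diverge. We shall prove that
\begin{description}
\item[(i)] a medium with such a point scatters every incoming wave (Theorem \ref{medium});
\item[(ii)] a source with such a point radiates (Theorem \ref{source});
\item[(iii)] one far-field pattern detects such a point (Theorem \ref{unique}), and the smooth domains having non-scattering energies can be characterized (Corollary \ref{char}).
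\end{description}

\subsection{Radiating sources in an inhomogeneous medium}

Let $\kappa>0$, let $\mathfrak n\in L^\infty(\R^n)$ equal $1$ outside a ball, and let $s\in L^2(\R^n)$ vanish in $D^e$. Let $v\in H^2_{loc}(\R^n)$ solve
\[
\Delta v+\kappa^2\mathfrak n v=s\quad\mbox{in }\R^n
\]
and satisfy the Sommerfeld radiation condition. Its far-field pattern is denoted by $v^\infty$.

\begin{theorem}[Characterization of radiating sources]\label{source}
Let $O\in\partial D$ be a weakly singular point of infinite order. Suppose that $\mathfrak n$ is analytic in $B_\epsilon$ and that $s=S$ in $D\cap B_\epsilon$, where $S\not\equiv0$ is analytic in $B_\epsilon$. Then $v^\infty\not\equiv0$. Moreover, $v|_{D^e}$ has no analytic continuation to a neighborhood of $O$.
\end{theorem}

This was known when $S(O)\neq0$ \cite[Section 7]{CV}. For planar points of finite order it was proved in \cite{LHY} when $|S(O)|+|\nabla S(O)|>0$.

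\subsection{Absence of non-scattering energies}

Let $q\in L^\infty(\R^n)$ equal $1$ in $D^e$. An \emph{incoming wave} is a solution $u^{in}\not\equiv0$ of $(\Delta+\kappa^2)u^{in}=0$ in a connected neighborhood of $\overline D$. The scattered field $u^{sc}\in H^2_{loc}(\R^n)$ satisfies the radiation condition and
\[
\Delta u^{sc}+\kappa^2q\,u^{sc}=\kappa^2(1-q)u^{in}\quad\mbox{in }\R^n.
\]
The total field is $u=u^{in}+u^{sc}$. We call $q$ \emph{admissible at $O$} if $q=Q$ in $D\cap B_\epsilon$ for some function $Q\not\equiv1$ analytic in $B_\epsilon$.

\begin{theorem}[Smooth non-analytic interfaces always scatter]\label{medium}
Suppose that $\partial D$ has a weakly singular point $O$ of infinite order at which $q$ is admissible. Then the far-field pattern of $u^{sc}$ is non-zero for every $\kappa>0$ and every incoming wave. Moreover, $u|_{D^e}$ has no analytic continuation to a neighborhood of $O$.
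\end{theorem}

\begin{theorem}[Local uniqueness]\label{unique}
Let $(D_1,q_1)$ and $(D_2,q_2)$ be two media, and let $G$ be the unbounded component of $\R^n\setminus\overline{D_1\cup D_2}$. Suppose that $\partial G\setminus\overline{D_2}$ contains a weakly singular point of infinite order of $\partial D_1$ at which $q_1$ is admissible. Then no incoming wave produces the same far-field pattern for both media.
\end{theorem}

Recall that $\kappa$ is a \emph{transmission eigenvalue} if there is a non-zero pair $(w,v)\in H^2_0(D)\times L^2(D)$ with $(\Delta+\kappa^2)v=0$ and $(\Delta+\kappa^2q)w=\kappa^2(1-q)v$ in $D$.

\begin{corollary}\label{char}
Let $D$ be a connected $C^\infty$ domain, and let $q|_D$ extend to a function which is analytic near $\overline D$ and nowhere equal to $1$. Then $\kappa>0$ is a non-scattering energy if and only if $\partial D$ is analytic and $\kappa$ is a transmission eigenvalue.
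\end{corollary}

For real $q>1$ there are infinitely many positive transmission eigenvalues (see \cite{CV2}). Such a smooth medium therefore has infinitely many non-scattering energies if its boundary is analytic, and none otherwise.

The closest earlier results are those of Cakoni and Vogelius \cite{CV} and of Salo and Shahgholian \cite{SS1}, who recognized a non-scattering interface as a free boundary. For analytic $q$ they showed that a non-scattering Lipschitz boundary is analytic at each point where
\begin{equation}\label{nondeg}
(q-1)\,u^{in}\neq0.
\end{equation}
Analyticity comes from the hodograph transform of Kinderlehrer and Nirenberg \cite{KN}, which degenerates where (\ref{nondeg}) fails. Since (\ref{nondeg}) is a condition on the unknown incoming wave, a given non-analytic point could not be used to exclude non-scattering energies. Salo and Shahgholian \cite{SS2} later allowed $u^{in}$ to vanish at non-$C^1$ points of convex or piecewise $C^1$ planar domains and at edge points; see \cite{KSS} for anisotropic media. They list higher regularity as open, even for the planar equation $\Delta w=x_1\chi_D$. The methods of \cite{HV,LHY} need a piecewise analytic curve from the outset. We refer to \cite{CV2} for a recent survey.

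Theorem \ref{key} below gives the step from $C^\infty$ to analytic without (\ref{nondeg}), in all dimensions and in particular in $\R^3$. We make no claim about boundaries of finite smoothness at points where (\ref{nondeg}) fails, nor about global uniqueness from one far-field pattern.

Here is the idea of the proof. The linearized free boundary problem is multiplication by a function $a$, which vanishes where (\ref{nondeg}) fails. We approximate the boundary by holomorphic functions using Newton's method, so each step requires division by $a$. Smoothness at $O$ makes the remainder of this division extremely small near $O$, and a three-lines inequality carries the smallness outwards along the complex zero set of $a$. A fixed loss of radius in each step would destroy analyticity. Two facts let us avoid it. First, elliptic regularity holds without loss in a complex domain which is almost invariant under $z\mapsto e^{i\theta}z$ (Lemma \ref{elliptic}). Second, the zero set of $a$ is almost radial down to very small scales, although the Taylor series of $a$ is not yet known to converge (Lemma \ref{radial}).

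Section \ref{sec:main} contains the regularity theorem and the results for media. Sources are treated in Section \ref{sec:source}, and Lemma \ref{radial} is proved in the Appendix.

\section{Weakly singular points of infinite order always scatter}\label{sec:main}

\subsection{Proofs of Theorems \ref{medium} and \ref{unique} and of Corollary \ref{char}}

\begin{theorem}\label{key}
Let $\cL=\sum_{|\alpha|\le2}c_\alpha(x)\partial^\alpha$ have analytic coefficients in $B_\epsilon$ and a real, positive definite principal part. Let $f\not\equiv0$ be analytic in $B_\epsilon$. Let $\varphi$ be real-valued and $C^\infty$ with $\varphi(0)=0$, and put $\Omega=B_\epsilon\cap\{x_n>\varphi(x')\}$, $\Gamma=B_\epsilon\cap\{x_n=\varphi(x')\}$. If $w\in H^2(\Omega)$ satisfies
\[
\cL w=f\quad\mbox{in }\Omega,\qquad w=\partial_\nu w=0\quad\mbox{on }\Gamma,
\]
then $\varphi$ is analytic near $0$.
\end{theorem}

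\begin{proof}[Proof of Theorem \ref{medium}]
Suppose that $u|_{D^e}$ has an analytic continuation $u^e$ to a ball about $O$. Then $(\Delta+\kappa^2)u^e=0$ in that ball. Near $O$, the function $w=u-u^e$ has zero Cauchy data on $\partial D$ and satisfies $(\Delta+\kappa^2Q)w=\kappa^2(1-Q)u^e$ in $D$. Theorem \ref{key} forces $(1-Q)u^e\equiv0$, so $u^e\equiv0$. By unique continuation $u=0$ near $\overline D$. Hence $u^{sc}$ is an entire radiating solution of the Helmholtz equation, so $u^{sc}=0$ and $u^{in}=0$, a contradiction.

If the far-field pattern vanished, Rellich's lemma would give $u=u^{in}$ in $D^e$, and $u^{in}$ would be such a continuation.
\end{proof}

\begin{proof}[Proof of Theorem \ref{unique}]
If the far-field patterns agree, the scattered fields agree in $G$. In a small ball about the singular point, the total field of the second medium is analytic and continues that of the first. This contradicts Theorem \ref{medium}.
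\end{proof}

\begin{proof}[Proof of Corollary \ref{char}]
If $u^{in}$ is not scattered, then $\partial D$ is analytic by Theorem \ref{medium}, and $(u^{sc},u^{in})$ is a transmission eigenpair. Conversely, let $\partial D$ be analytic and let $(w,v)$ be an eigenpair. Then $w\in H_0^2(D)$ solves $(\Delta+\kappa^2)(q-1)^{-1}(\Delta+\kappa^2q)w=0$, so it is analytic up to the boundary \cite{MN}. Thus $v$ extends analytically to a neighborhood of $\overline D$, and $v\not\equiv0$ by unique continuation for $w$. The scattered field of this incoming wave is the extension of $w$ by zero.
\end{proof}

\begin{remark}\rm
Theorem \ref{key} contains the conjecture of \cite[Remark 2.3]{LHY}. Let $(\Delta+q_j)w_j=0$ near $O$, with constants $q_1\ne q_2$, and let $w_1,w_2$ have equal Cauchy data on a smooth curve which is not analytic at $O$. Then $(\Delta+q_1)(w_1-w_2)=(q_2-q_1)w_2$, whence $w_2\equiv0$ and $w_1\equiv0$. In that conjecture both fields are given on both sides of the curve. In the scattering problem the interior field is known on one side only, and this is the main difficulty.
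\end{remark}

\subsection{Important lemmata}

We prepare the proof of Theorem \ref{key}. Adding a dummy variable if necessary, we assume $n\ge3$, and we put $d=n-1$. After a linear change of variables, the principal part of $\cL$ at $O$ is $\Delta$ and $\nabla\varphi(0)=0$. By elliptic regularity, $w$ is $C^\infty$ up to $\Gamma$.

For a small function $\psi(x')$, possibly complex-valued, the substitution $x_n=y+\psi(x')$ turns $\cL$ and $f$ into
\[
\cL_\psi=\sum c_\alpha(x',y+\psi)\mathrm D^\alpha,\qquad f_\psi=f(x',y+\psi),
\]
where $\mathrm D_j=\partial_j-(\partial_j\psi)\partial_y$ for $j\le d$ and $\mathrm D_n=\partial_y$. Let $a_\psi(x')$ be the quotient of $f_\psi$ by the coefficient of $\partial_y^2$ in $\cL_\psi$, taken at $y=0$. It is an analytic function of $(x',\psi,\nabla\psi)$. In a half-ball $B_r^+=B_r\cap\{y>0\}$, the function $W(x',y)=w(x',y+\varphi(x'))$ satisfies
\begin{equation}\label{W}
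\cL_\varphi W=f_\varphi,\qquad W=\partial_yW=0\ \mbox{ and }\ \partial_y^2W=a_\varphi\quad\mbox{on }y=0.
\end{equation}
Write $|\chi|_j=\sum_{|\alpha|\le j}|\partial^\alpha\chi|$. If $\cL_\psi V=f_\psi$ and $\chi=\chi(x')$, then
\begin{equation}\label{good}
\cL_{\psi+\chi}(V+\chi\partial_yV)-f_{\psi+\chi}=O\big(|\chi|_2^2\,(1+|V|_3)\big)
\end{equation}
as long as $|\psi|_2$ and $|\chi|_2$ are bounded. Indeed, the terms of first order in $\chi$ add up to $\chi\,\partial_y(\cL_\psi V-f_\psi)=0$. This is Alinhac's ``good unknown'' \cite{Al}.

The \emph{Lie norm} of $\zeta=x+i\xi\in\C^n$ is $\|\zeta\|_L=(|x|^2+|\xi|^2+2|x\wedge\xi|)^{1/2}$. It is a complex norm, and $(\zeta-x^*)\cdot(\zeta-x^*)\ne0$ for every real $x^*$ with $|x^*|>\|\zeta\|_L$; see \cite{Mo,Si}. Fix $\beta=10^{-8}$ and define
\begin{gather*}
p(\zeta)=\|\zeta\|_L+\beta^2|\Im\zeta|,\\
U_r=\{z\in\C^d: p(z,0)<r\},\qquad \widehat U_r=\{(z,y)\in\C^d\times[0,\infty):p(z,y)<r\}.
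\end{gather*}
These sets are convex, $|\zeta|\le p(\zeta)\le2|\zeta|$, and $p(x)=|x|$ for real $x$. Moreover,
\begin{equation}\label{rot}
p(e^t\zeta)\le p(\zeta)\exp\big(\Re t+\beta^2\min(|\Im t|,2)\big),\qquad t\in\C.
\end{equation}
Let $\mathcal O(\widehat U_r)$ be the space of locally bounded measurable functions on $\widehat U_r$ which are holomorphic in $z$. They are determined by their values at real points.

\begin{lemma}\label{elliptic}
Let $E=\sum_{|\alpha|\le2}e_\alpha\partial^\alpha$, where the $e_\alpha\in\mathcal O(\widehat U_1)$ are bounded by a sufficiently small constant depending only on $n$.
\begin{itemize}
\item[(i)] For $G\in L^{2n}(B_1^+)$ there is $Z$ with $(\Delta+E)Z=G$, $Z(\cdot,0)=0$ and $\|Z\|_{W^{2,2n}}\le C\|G\|_{L^{2n}}$.
\item[(ii)] Let $v\in W^{2,2n}(B_1^+)$, $v(\cdot,0)=0$ and $(\Delta+E)v=G\in\mathcal O(\widehat U_1)$. Then $\partial^\alpha v\in\mathcal O(\widehat U_1)$ for $|\alpha|\le2$, and
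\[
|v|_2\le Ch^{-3}\Big(\sup_{B_1^+}|v|+\sup_{\widehat U_1}|G|\Big)\quad\mbox{in }\widehat U_{1-h},\quad 0<h<1.
\]
\end{itemize}
\end{lemma}

\begin{proof}
Put $\varrho=1-p$, a concave function. We first allow both signs of $y$ and prove:
\begin{equation}\label{claim}
\mbox{if $|v|\le1$ in $B_1$, $\Delta v=G\in\mathcal O$ and $|G|\le\varrho^{-2}$, then $v,\nabla v\in\mathcal O$ and $|v|_1\le C/\varrho$.}
\end{equation}
The argument uses the complex cones of E.~Hopf \cite{Ho}. Fix $\zeta=x+i\xi$ with $\xi_n=0$ and $p(\zeta)<1$, and let $2\lambda=1-\|\zeta\|_L=\varrho(\zeta)+\beta^2|\xi|$. There is a real ball $B\subset B_{1-\lambda}$, with centre $x_0$ and radius $R$, such that
\begin{equation}\label{ball}
\lambda\le R\le C\lambda,\qquad\|\zeta-x_0\|_L\le R-\lambda/2.
\end{equation}
If $\lambda\ge\beta^4/20$, take $B=B_{1-\lambda}$. Otherwise take $R=10\lambda/\beta^4$ and $x_0=(1-\lambda-R)x/|x|$. Split $\xi$ into its parts parallel and orthogonal to $x$. Then $\|\zeta\|_L^2=(|x|+|\xi_\perp|)^2+|\xi_\parallel|^2$ and $|x_0|\le|x|$, so $\|\zeta-x_0\|_L^2\le(R-\lambda)^2+4\lambda^2/\beta^4\le(R-\lambda/2)^2$.

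In $B$ write $v=N+H$, where $N$ is the Newton potential of $G|_B$ and $H$ is harmonic. Since $|G|\le\lambda^{-2}$ in $B$, both are bounded there by $C$. With the fundamental solution $\Phi$, polar coordinates about $x\in B$ give
\[
N(x)=\int_{\partial B}\int_0^1G\big(x+\tau(x^*-x)\big)\,\tau\,\Phi(x-x^*)\;(x^*-x)\cdot\nu\;d\tau\,dS(x^*).
\]
The same formula with $\nabla\Phi$ in place of $\tau\Phi$ gives $\nabla N$. These formulae and the Poisson integral of $H$ continue $v$ and $\nabla v$ holomorphically in $z$ to $\{p<1,\ \|\cdot-x_0\|_L<R\}$. The continuations from different balls agree, because their domains are convex and invariant under conjugation. By (\ref{ball}), scaling and compactness, the kernels at $\zeta$ are bounded by the natural powers of $R$. Also
\[
\int_0^1|G(\zeta+\tau(x^*-\zeta))|\,d\tau\le\int_0^1\frac{d\tau}{((1-\tau)\varrho(\zeta)+\tau\lambda)^2}=\frac1{\lambda\varrho(\zeta)}.
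\]
Hence $|v|_1(\zeta)\le CR/(\lambda\varrho(\zeta))+C/R\le C/\varrho(\zeta)$, which is (\ref{claim}).

Let $\mathcal X$ be the Banach space of $G\in\mathcal O(\widehat U_1)$ with finite norm $\|G\|_{L^{2n}(B_1^+)}+\sup\varrho|G|$. Let $v\in W^{2,2n}(B^+_1)$ vanish on $y=0$, with $\Delta v\in\mathcal X$. By Cauchy's estimate, (\ref{claim}) applies to multiples of the odd extensions of $v$ and $\partial_jv$, $j\le d$. Recovering $\partial_y^2v$ from $\Delta v$, we get
\begin{equation}\label{X}
\sum_{|\alpha|\le2}\|\partial^\alpha v\|_{\mathcal X}\le C\big(\|v\|_{W^{2,2n}}+\|\Delta v\|_{\mathcal X}\big).
\end{equation}
Let $\mathcal TG$ solve the Poisson equation in $B_1$ for the odd extension of $G$, with zero boundary values. By (\ref{X}), $E\mathcal T$ has norm at most $1/2$ on both $L^{2n}$ and $\mathcal X$. Thus $Z=\mathcal T(I+E\mathcal T)^{-1}G$ proves (i).

In (ii), suppose first that $G$ is bounded. The function $H=v-\mathcal T\Delta v$ is harmonic, and $(I+E\mathcal T)\Delta v=G-EH\in\mathcal X$. So $\Delta v\in\mathcal X$ and $\varrho|v|_2\le C(\|v\|_{W^{2,2n}}+\sup|G|)$. Apply this with the radius $1-h/2$ in place of $1$, and use the standard local estimate $\|v\|_{W^{2,2n}(B^+_{1-h/2})}\le Ch^{-2}\sup_{B_1^+}(|v|+|G|)$.
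\end{proof}

For a polynomial $\Pi$ on $\C^d$ put $\|\Pi\|=\max_{|\zeta|\le1}|\Pi(\zeta)|$.

\begin{lemma}\label{division}
Let $m\ge0$ be an integer.
\begin{itemize}
\item[(i)] There is $\delta_0\in(0,1/2)$ such that every polynomial $\Pi$ of degree at most $m$ admits a vector $e\in\C^d$, $|e|\le1/2$, with $|\Pi(\zeta+\lambda e)|\ge2\delta_0\|\Pi\|$ for $|\lambda|=1$ and $|\zeta|\le\delta_0$.
\end{itemize}
Let $K_r=B_r'$, or let $K_r=U_r$ and all functions be holomorphic. Suppose that $|a|_{m+1}\le C$ and $\max_{|\alpha|=m}|\partial^\alpha a|\ge c>0$ in $K_r$. Then, for small $r$, the following hold.
\begin{itemize}
\item[(ii)] If $\chi$ is holomorphic in a ball $\{|z'-z|\le t\}\subset U_r$, then $|\chi(z)|\le Ct^{-m}\sup_{|z'-z|\le t}|a\chi|$.
\item[(iii)] If $|\chi|_M\le C_M$ in $K_r$, $0<t\le r/2$ and $j<M$, then
\[
t^j\|\chi\|_{C^j(K_r)}\le C_M'\Big(t^{-m}\sup_{K_{r-t}}|a\chi|+t^{M-m}\Big).
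\]
\end{itemize}
In (iii), how small $r$ must be depends also on $M$.
\end{lemma}

\begin{proof}
For each $\Pi\ne0$ there is $e$ such that $\Pi(\lambda e)\neq0$ on $|\lambda|=1$. So (i) follows by compactness. The Taylor polynomial $\Pi$ of degree $m$ of $\zeta\mapsto a(z+t\zeta)$ satisfies
\begin{equation}\label{taylor}
\|\Pi\|\ge ct^m,\qquad a(z+t\zeta)=\Pi(\zeta)+O(t^{m+1})\quad\mbox{for bounded }\zeta.
\end{equation}
Thus (i) and the maximum principle give (ii).

For (iii), fix $x\in K_r$ and let $\Psi$ be the Taylor polynomial of $\chi$ at $x$ of degree $M-1$. The set $K_{r-t}$ contains a ball $B$ of radius $t/2$ within distance $2t$ of $x$. For polynomials of bounded degree, the norm of a product is comparable to the product of the norms. So (\ref{taylor}) gives $t^m\sup_B|\Psi|\le C'_M\sup_B|a\Psi|\le C'_M(\sup_B|a\chi|+t^M)$. This bounds the coefficients of $\Psi$.
\end{proof}

\begin{lemma}\label{radial}
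Let a formal series $\hat a\in\C[[z]]$, constants $A_\alpha$, an integer $m\ge0$ and $\delta>0$ be given. There are $M_0$ and $r_0>0$ with the following property. Let $r\le r_0$ and $0<\eta\le1/2$. Let $F$ be holomorphic in $U_r$, with $|\partial^\alpha F|\le A_\alpha$ for $|\alpha|\le M_0$, and let $F-\hat a$ vanish at $0$ to order at least $\eta^{-M_0}$. Then for each $z\in U_{(1-\eta)r}$ there is $\xi\in\C^d$ such that $|\xi-z|\le\delta r$ and
\[
|\xi\cdot\nabla\partial^\alpha F(z)|\le(m+3)\big(1+\log(1/\eta)\big)|\partial^\alpha F(z)|+(\eta r)^{m+1},\qquad|\alpha|\le m.
\]
\end{lemma}

For one fixed holomorphic germ, inequalities of this kind follow from the curve selection lemma; compare \cite{BL}. What matters here is that $\hat a$ may diverge and that $z$ may lie very near $\partial U_r$. The proof is postponed to the Appendix.

The proof of Theorem \ref{key} splits into two cases.

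Case (i): $a_\varphi$ vanishes at $0$ to a finite order $m\ge0$.

Case (ii): $a_\varphi$ is flat at $0$, that is, all its derivatives vanish there.

\subsection{Proof of Theorem \ref{key} in Case (i): $a_\varphi$ has finite order $m$}

Constants $C,c$ depend only on $\cL,f,\varphi,w$. We use an integer $M\ge100(m+C_1+2)$, where $C_1$ is the absolute exponent in (\ref{compare}) below; $M$ will be fixed in Step 4. Put $\Lambda=100M$. All radii are at most $r_0$, which is chosen after $M$. It is so small that the constants $C_M$ depending on $M$ are absorbed by the small powers of $r$ or $\ve$ which we give away.

\medskip
\textbf{Step 1: Approximate solutions.} Let $0<\ve\le r^\Lambda$. We call $(\psi,V)$ an \emph{$(r,\ve)$-approximation} if
\begin{itemize}
\item[(A1)] $\psi$ is holomorphic in $U_r$, and $|\partial^\alpha\psi-\partial^\alpha\varphi(0)|\le1-r$ there for $|\alpha|\le M$;
\item[(A2)] $\|\psi-\varphi\|_{C^2(B_r')}\le\ve^{3/4}$;
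\item[(A3)] $V\in W^{2,2n}(B_r^+)$, $\cL_\psi V=f_\psi$, $V(\cdot,0)=0$, and $\|V-W-(\psi-\varphi)\partial_yW\|_{C^1(B_r^+)}\le\ve^{3/2}$;
\item[(A4)] $g:=\partial_yV(\cdot,0)$ extends holomorphically to $U_r$, and $|g|\le\ve$ there.
\end{itemize}
These conditions persist if $r$ is decreased or $\ve$ is increased. We record four facts.

(a) If (A1) and (A2) hold, then $|\psi|_1\le Cr$ in $U_r$. So Lemma \ref{elliptic} applies to $\cL_\psi$ after dilation by $r$. By (\ref{good}) for $(\varphi,W)$ and Lemma \ref{elliptic}(i), there is then a $V$ satisfying (A3).

(b) Lemma \ref{division}(iii), with the factor $1$ and $t=\ve^{1/M}$, gives $\|\psi-\varphi\|_{C^{m+2}(B_r')}\le\ve^{1/2}$. Hence $a_\psi$ satisfies the hypotheses of Lemma \ref{division} in $U_r$, with constants independent of $M$. If $P$ is the leading homogeneous part of $a_\varphi$, then
\begin{equation}\label{leading}
a_\psi(z)=P(z)+O(|z|^{m+1}+\ve^{1/2}).
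\end{equation}

(c) By (A3) and (\ref{W}),
\begin{equation}\label{real}
g=a_\varphi\,(\psi-\varphi)+O(\ve^{3/2})\quad\mbox{in }B_r'.
\end{equation}

(d) Let $N\ge\Lambda$. Let $\psi$ be the Taylor polynomial of $\varphi$ of any degree $j\ge2N$, and let $V$ be the Cauchy--Kovalevski solution of $\cL_\psi V=f_\psi$ with zero data on $y=0$. Then $g=0$, and the recursion for the Taylor coefficients shows that $V-W=O(|x|^{j})$. So $(\psi,V)$ is an $(r,r^N)$-approximation for all sufficiently small $r$.

\medskip
\textbf{Step 2: Comparison of two approximations.} Let $(\psi,V)$ be an $(r,\ve)$-approximation, and let $(\tilde\psi,\tilde V)$ satisfy (A1)--(A3) with the same $r,\ve$. Put $\chi=\tilde\psi-\psi$, $X=\sup_{U_r}|\chi|$ and $\tilde g=\partial_y\tilde V(\cdot,0)$. We claim that $\tilde g$ is holomorphic in $U_r$ and that
\begin{equation}\label{compare}
|\tilde g-g-a_\psi\chi|\le Ct^{-C_1}(\ve^{3/2}+X^2)\quad\mbox{in }U_{r-t},\quad0<t\le r/2,
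\end{equation}
with an absolute exponent $C_1$.

By Lemma \ref{elliptic}(ii), Cauchy's estimate and the $y$-derivative of the equation, the derivatives of $V$ up to order three belong to $\mathcal O(\widehat U_r)$. In $\widehat U_{r-t/2}$ they are bounded by a fixed power of $1/t$. Consider
\[
v=\tilde V-V-\chi\,\partial_yV+\chi g.
\]
It vanishes on $y=0$, and it is $O(\ve^{3/2})$ in $B_r^+$ by (A2)--(A4). By (\ref{good}), $\cL_{\tilde\psi}v$ is bounded in $\widehat U_{r-t/2}$ by $X^2+X\ve$ times a fixed power of $1/t$. So Lemma \ref{elliptic}(ii) bounds $\partial_yv(\cdot,0)=\tilde g-g-\chi\,\partial_y^2V(\cdot,0)$ in $U_{r-t}$. Finally, the equation for $V$ gives $\partial_y^2V(\cdot,0)=a_\psi+O(|g|_1)$. This proves (\ref{compare}).

If both pairs are $(r,\ve)$-approximations, then
\begin{equation}\label{close}
X\le\ve^{0.9}.
\end{equation}
Indeed, $|\chi|\le r^M$ in $B_r'$ and $|\chi|_M\le C_M$ in $U_r$, so $X\le C_Mr^M$ by Taylor's formula. We may therefore take $t=X^{2/M}$ in (\ref{compare}) and in Lemma \ref{division}(iii). This gives $X\le C_MX^{-1/50}(\ve+X^2)$, and (\ref{close}) follows.

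\medskip
\textbf{Step 3: An inequality for three radii.} For $\omega>0$ put
\[
r_1=e^\omega r,\qquad r_2=e^{-\omega}r,\qquad h=\beta\min(\omega,1),\qquad\vartheta=\frac12-\frac{6h}\omega.
\]
Let $T$ be the strip $\{|\Re t+10h|\le\omega\}$ if $\omega\ge1$, and the part of this strip where $|\Im t|\le\omega/\beta$ if $\omega<1$. Let $z_0\in U_{e^{3h}r}$ and $|\zeta|\le1$. By (\ref{rot}), the point $e^t(z_0+hr\zeta)$ lies in $U_{e^{-h}r_1}$ for $t\in T$, and in $U_{e^{-h}r_2}$ for $t$ on the left side of $T$. The harmonic measure of the left side at $t=0$ is at least $\vartheta$. It equals $1/2-5h/\omega$ for the strip, and the short sides of the rectangle have harmonic measure less than $\beta$.

Let $(\psi_i,V_i)$ be $(r_i,\ve_i)$-approximations, $i=1,2$, with
\begin{equation}\label{range}
\ve_1^{1.2}\le\ve_2\le\ve_1\le(hr_2)^\Lambda.
\end{equation}
Write $a=a_{\psi_1}$, and assume the following condition.
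\begin{itemize}
\item[(R)] For each $z_0\in U_{e^{3h}r}$ there is a polynomial $\Pi\neq0$ of degree at most $m$ such that
\[
\big|e^{-mt}a\big(e^t(z_0+hr\zeta)\big)-\Pi(\zeta)\big|\le\delta_0\|\Pi\|\qquad\mbox{for }t\in T,\ |\zeta|\le1.
\]
\end{itemize}
We claim that there is an $(r,\ve)$-approximation with
\begin{equation}\label{three}
\ve\le Ch^{-n-m}\ve_*,\qquad\ve_*:=\ve_1^{1-\vartheta}\ve_2^{\vartheta}.
\end{equation}

\emph{Local division.} Step 2 at the radius $r_2$ gives
\begin{equation}\label{inner}
|g_1+a(\psi_2-\psi_1)|\le2\ve_2\quad\mbox{in }U_{e^{-h}r_2}.
\end{equation}
Fix $z_0\in U_{e^{3h}r}$, and let $e$ be the vector which Lemma \ref{division}(i) attaches to the polynomial in (R). For $|z-z_0|\le\delta_0hr$ and $t\in T$ set
\[
I(t,z)=\frac1{2\pi i}\oint_{|\lambda|=1}\frac{g_1}{a}\big(e^t(z+hr\lambda e)\big)\frac{d\lambda}\lambda,\qquad \mathcal R(t,z)=g_1(e^tz)-a(e^tz)I(t,z).
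\]
By (R), the denominator does not vanish and has modulus at least $\delta_0|a(e^tz)|/2$. So $\mathcal R$ is holomorphic and $|\mathcal R|\le C\ve_1$. By the mean value property, $\mathcal R$ is unchanged when a holomorphic multiple of $a$ is added to $g_1$. Hence (\ref{inner}) gives $|\mathcal R|\le C\ve_2$ on the left side of $T$. By the two-constants theorem, $\chi_{z_0}:=-I(0,\cdot)$ satisfies
\[
|g_1+a\chi_{z_0}|\le C\ve_*\qquad\mbox{for }|z-z_0|\le\delta_0hr.
\]

\emph{Gluing.} Take a partition of unity on $U_{e^{3h}r}$, with gradients $O(1/(hr))$, subordinate to balls of radius $\delta_0hr/2$ with bounded overlap. Use it to patch the functions $\chi_{z_0}$ into one function $\chi^\sharp$. By Lemma \ref{division}(ii), they differ by at most $C(hr)^{-m}\ve_*$ where these balls overlap. So $|\bar\partial\chi^\sharp|\le C(hr)^{-m-1}\ve_*$.

As $U_{e^{3h}r}$ is convex, H\"ormander's theorem \cite[Theorem 4.4.2]{Hor} gives $\chi^\flat$ with $\bar\partial\chi^\flat=\bar\partial\chi^\sharp$ and $\|\chi^\flat\|_{L^2}\le Cr\|\bar\partial\chi^\sharp\|_{L^2}$. The interior estimate for $\bar\partial$ on balls of radius $chr$ yields $|\chi^\flat|\le Ch^{-n-m}r^{-m}\ve_*$ in $U_{e^{2h}r}$. There $|a|\le Cr^m$, by (\ref{leading}). Thus $\chi=\chi^\sharp-\chi^\flat$ is holomorphic, and
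\[
|g_1+a\chi|\le\ve':=Ch^{-n-m}\ve_*\quad\mbox{in }U_{e^{2h}r},\qquad\ve'\ge\ve_1^{1.2}.
\]

\emph{The Newton step.} We may assume $2\ve'\le\ve_1$, since otherwise $(\psi_1,V_1)$ itself proves (\ref{three}). Put $r'=e^hr$ and $\tilde\psi=\psi_1+\chi$. Lemma \ref{division}(ii), Cauchy's estimate and (\ref{range}) give $|\chi|_M\le\ve_1^{0.9}\le r_1-r'$ in $U_{r'}$. So $\tilde\psi$ satisfies (A1) for $r'$. By (\ref{real}) and (A2),
\[
a_\varphi(\tilde\psi-\varphi)=g_1+a\chi+O(\ve_1^{3/2})=O(\ve')\quad\mbox{in }B'_{r'}.
\]
Lemma \ref{division}(iii) with $t=(\ve')^{1/M}$ now gives (A2) for $(r',\ve')$. By Step 1(a) there is $\tilde V$ satisfying (A3) for $(r',\ve')$. Finally, (\ref{compare}) for $(r',\ve_1)$ with $t=r'-r$ shows that $|\tilde g|\le2\ve'$ in $U_r$. Hence $(\tilde\psi,\tilde V)$ is an $(r,2\ve')$-approximation, and (\ref{three}) is proved.

\medskip
\textbf{Step 4: Verification of (R).} We show that $M$ and $r_0$ can be chosen so that (R) follows from (\ref{range}) and the following condition.
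\begin{itemize}
\item[(J)] There is a polynomial $\pi$ with $|\pi|_M\le\ve_1^{1/2}$ in $U_{r_1}$ such that $\psi_1+\pi$ and $\varphi$ have the same Taylor polynomial of degree $K:=\lceil h^{-M}\rceil$.
\end{itemize}
First let $h<h_0$, where $h_0<\beta$ is a small constant. Then $|t|\le Ch$ on $T$, and $r_1\le er$. Apply Lemma \ref{radial} to $F=a_{\psi_1+\pi}$ in $U_{r_1}$, with $\eta=h$ and with $\hat a$ the Taylor series of $a_\varphi$. By (A1), the bounds $A_\alpha$ for $|\alpha|<M$ can be taken independent of $M$. So the lemma applies once $M>M_0$. Since $|F-a|_{m+1}\le C\ve_1^{1/2}$, we obtain $\xi$ with $|\xi-z_0|\le\delta r_1$ and
\[
|\xi\cdot\nabla\partial^\alpha a(z_0)|\le C\log(1/h)\,|\partial^\alpha a(z_0)|+C(hr)^{m+1},\qquad|\alpha|\le m.
\]
Let $\Pi$ be the Taylor polynomial of degree $m$ of $a(z_0+hr\zeta)$. The last inequality and (\ref{taylor}) give $\|r^{-1}\xi\cdot\nabla\Pi\|\le Ch\log(1/h)\|\Pi\|$. Moreover,
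\[
e^t(z_0+hr\zeta)=z_0+hr\Big(\zeta+\frac th\,\frac\xi r+O(\delta+h)\Big).
\]
So the left side of (R) is at most $C(\delta+h\log(1/h))\|\Pi\|$. We fix $\delta$ and $h_0$ so that this is at most $\delta_0\|\Pi\|$, and then we fix $M>M_0$.

If $h\ge h_0$, take $\Pi(\zeta)=P(z_0+hr\zeta)$, so that $\|\Pi\|\ge c(h_0r)^m$. By (\ref{leading}) and (\ref{range}), the left side of (R) is at most $Cr^mr_1$. So (R) holds if $r_0$ is small.

\medskip
\textbf{Step 5: Iteration.} Let $b(\tau)=\tau-\log(1+\tau)$ for $\tau\ge0$. It is convex, $b(0)=0$, and $b(\tau)/\tau^2$ is decreasing. For $\sigma_0\ge\log(1/r_0)$, we say that $\mathcal A(N,\sigma_0)$ holds if for every $\sigma\ge\sigma_0$ there is an $(e^{-\sigma},e^{-E(\sigma)})$-approximation, where
\[
E(\sigma)=2\Lambda\sigma+Nb(\sigma-\sigma_0).
\]
We claim that there is $C_2$, depending on $M$, such that
\begin{equation}\label{double}
\mathcal A(N,\sigma_0)\ \Longrightarrow\ \mathcal A(2N,\sigma_0+\eta)\qquad\mbox{if }0<\eta\le1\mbox{ and }N\ge C_2\eta^{-M-2}.
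\end{equation}
Put $\sigma'=\sigma_0+\eta$. The approximations required by $\mathcal A(2N,\sigma')$ exist for $\sigma\le\sigma'+\eta$, because $b(\tau+\eta)\ge2b(\tau)$ for $\tau\le\eta$. By Step 1(d), they also exist for all $\sigma$ beyond some number $S$.

Suppose that $\mathcal A(N',\sigma')$ holds for some $N'\in[N,2N]$, as it does for $N'=N$, and let $E$ be the corresponding function. We shall improve the exponent from $E(\sigma)$ to $E(\sigma)+1$ for all $\sigma\ge\sigma'+\eta$. This raises $N'$ to $\min(2N,N'+1/b(S))$, and (\ref{double}) follows after finitely many repetitions.

Let $\tau=\sigma-\sigma'\ge\eta$ and $\bar\tau=\min(\tau,1)$. We use Step 3 with
\[
r=e^{-\sigma},\qquad\omega=\tau/100,\qquad\ve_1=e^{-E(\sigma-\omega)},\qquad\ve_2=e^{-E(\sigma+\omega)}.
\]
Here $\beta\bar\tau/100\le h\le\beta\bar\tau$ and $N'b(\tau-\omega)\ge cN'\bar\tau^2\ge cC_2\bar\tau^{-M}$. Also $E(\sigma+\omega)\le1.2E(\sigma-\omega)$. So for large $C_2$ the inequalities (\ref{range}) hold, and $K/(N'\bar\tau^2)$ is as small as we wish.

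To check (J), take approximations $\psi^{(i)}$ at the radii $e^{-i}r_1$, $0\le i\le i_*$, with errors $e^{-E(\sigma-\omega+i)}\le\ve_1e^{-0.3N'i}$ and with $\psi^{(0)}=\psi_1$. For $i_*$ large, Step 1(d) lets us take for $\psi^{(i_*)}$ a Taylor polynomial of $\varphi$ of degree at least $K$. Let $\pi$ be the Taylor polynomial of degree $K$ of $\psi^{(i_*)}-\psi_1$. Apply (\ref{close}) to $\psi^{(i+1)}-\psi^{(i)}$ and use Cauchy's estimate for its homogeneous parts. For $|z|\le2r_1$ this gives
\[
|\pi(z)|\le\sum_{i\ge0}2e^{(i+3)K}\big(\ve_1e^{-0.3N'i}\big)^{0.9}\le\ve_1^{0.8}.
\]
Hence (J) holds, and so does (R).

On $[\sigma-\omega,\sigma+\omega]$ we have $E''\ge N'(1+2\tau)^{-2}$ and $E'\le2\Lambda+2N'\bar\tau\le4N'\bar\tau$. Therefore
\[
(1-\vartheta)E(\sigma-\omega)+\vartheta E(\sigma+\omega)-E(\sigma)\ge\frac{N'\omega^2}{2(1+2\tau)^2}-48hN'\bar\tau\ge\Big(\frac{10^{-4}}{18}-48\beta\Big)N'\bar\tau^2.
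\]
The bracket is positive. For large $C_2$ the right side exceeds $1+\log(Ch^{-n-m})$, so (\ref{three}) gives the exponent $E(\sigma)+1$. This proves (\ref{double}).

Now choose $N_0$ such that $2^jN_0\ge C_2(j+1)^{2M+4}$ for all $j\ge0$. By Step 1(d), $\mathcal A(N_0,\sigma_0)$ holds for some $\sigma_0$. Applying (\ref{double}) with $\eta=(j+1)^{-2}$ for $j=0,1,\dots$, we get $\mathcal A(N,\sigma_0+2)$ for every $N$. Thus at the fixed radius $r=e^{-\sigma_0-3}$ there are $(r,\ve)$-approximations with $\ve$ arbitrarily small. Their first components are holomorphic and uniformly bounded in $U_r$, and they converge to $\varphi$ in $B_r'$. By Montel's theorem, $\varphi$ extends holomorphically to $U_r$. \hfill$\Box$

\subsection{Proof of Theorem \ref{key} in Case (ii): $a_\varphi$ is flat}

The Taylor series of $\varphi$ is now a formal root of $f(x',\cdot)=0$. There are only finitely many formal roots, because $\C[[x]]$ is factorial and $f\not\equiv0$. By Artin's theorem \cite{Ar}, each is approximated to any order by convergent roots. Hence the series converges to an analytic function $\varphi_0$, and $\chi:=\varphi-\varphi_0$ is flat. We must show that $\chi=0$ near $0$.

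Write $f=(x_n-\varphi_0)^lf_1$, where $f_1$ does not vanish identically on $\Gamma_0=\{x_n=\varphi_0\}$. The Cauchy--Kovalevski solution of $\cL w_0=f$ with zero data on $\Gamma_0$ has the form $w_0=(x_n-\varphi_0)^{l+2}w_1$, with $w_1\not\equiv0$ on $\Gamma_0$. The difference $v=w-w_0$ solves $\cL v=0$ in $\Omega$. It is flat at $O$, since the two Cauchy problems are formally the same.

Use boundary normal coordinates $(x',y)$ of $\Gamma$ for the metric defined by the principal part of $\cL$. Then
\[
k(x'):=v(x',0)=O(|\chi|^{l+2}),\qquad\partial_yv(x',0)=a\,\chi^{l+1},
\]
where $a$ is smooth and not flat at $0$. Let $v_1$ be the odd extension in $y$ of $v-k$. It is of class $C^{1,1}$. The principal coefficients have no mixed $(x',y)$ entries, so their even extension is a Lipschitz matrix $A$ with $A(0)=I$ and
\begin{equation}\label{ineq}
|\operatorname{div}(A\nabla v_1)|\le C\big(|v_1|_1+|k|_2\big).
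\end{equation}
Fix $\gamma<1$ with $\gamma^3(l+2)>l+1$. The functions $k$, $\chi$ and $v_1|_{y\ge0}$ are smooth and flat. So Lemma \ref{division}(iii) and the usual interpolation inequality, with $M$ large, give for all small $r$
\begin{equation}\label{interp}
\|k\|_{C^2(B_r')}\le\sup_{B_r'}|k|^\gamma,\qquad\sup_{B_r'}|\chi|^{l+1}\le\sup_{B_r'}|a\chi^{l+1}|^\gamma\le\|v_1\|_{L^2(B_r)}^{\gamma^2}.
\end{equation}
Since $k=O(|\chi|^{l+2})$, there is a small $R>0$ such that
\begin{equation}\label{layer}
\int_{B_r}|k|_2^2\le\int_{B_r}|v_1|^2\qquad\mbox{for }r\le R.
\end{equation}

We use the Carleman estimate of Escauriaza and Vessella in the form given in \cite[Theorem 2.1]{NRT}. There is an increasing function $\rho=\rho(|x|)$, comparable to $|x|$, such that for large $\tau$ and all $Z\in H^2$ supported in $B_{2R}\setminus\{O\}$,
\[
\int\tau\rho^{1-2\tau}|\nabla Z|^2+\tau^3\rho^{-1-2\tau}|Z|^2\le C\int\rho^{2-2\tau}|\operatorname{div}(A\nabla Z)|^2.
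\]
By flatness, it applies to $v_1$ times a cut-off function equal to $1$ in $B_R$. The weight $\rho^{2-2\tau}$ is radially decreasing, so (\ref{layer}) implies $\int_{B_R}\rho^{2-2\tau}|k|_2^2\le\int_{B_R}\rho^{2-2\tau}|v_1|^2$. Thus, inside $B_R$, every term on the right of (\ref{ineq}) is absorbed. We are left with
\[
\int_{B_R}\rho^{-2\tau}|v_1|^2\le C\rho(R)^{-2\tau}.
\]
Letting $\tau\to\infty$ gives $v_1=0$ in $B_R$, and then $\chi=0$ near $0$ by (\ref{interp}). \hfill$\Box$

\section{Characterization of radiating sources}\label{sec:source}

\begin{proof}[Proof of Theorem \ref{source}]
Suppose that $v|_{D^e}$ has an analytic continuation $v^e$ to a ball about $O$. Since $\mathfrak n$ is analytic, $(\Delta+\kappa^2\mathfrak n)v^e=0$ in that ball. Near $O$, the function $w=v-v^e$ has zero Cauchy data on $\partial D$ and solves $(\Delta+\kappa^2\mathfrak n)w=S$ in $D$. By Theorem \ref{key}, $\partial D$ is analytic at $O$, contrary to the hypothesis.

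If $v^\infty\equiv0$, then $v=0$ in $D^e$ by Rellich's lemma and unique continuation. The zero function is then such a continuation.
\end{proof}

\section{Appendix: Proof of Lemma \ref{radial}}

We construct a holomorphic curve from the origin to the given point, along which each derivative of $F$ behaves like a power of the distance to the origin. Its tangent will be $\xi$. The curve is improved finitely many times, each time at a much smaller scale. To handle these scales we use an ultrapower; see \cite{Go} for transfer and countable saturation, and \cite{EP} for valued fields.

Suppose that the lemma is false. Choose a sequence of counterexamples with $M_0\to\infty$ and $r\to0$, and pass to the ultrapower ${}^*\C$ along a non-principal ultrafilter. We obtain an infinitesimal $r$, a number $\eta\le1/2$, an internal holomorphic function $F$ on $U_r$, and a point $z^0\in U_{(1-\eta)r}$ for which no $\xi$ exists. The derivatives of $F$ of standard order are finite. The difference $F-\hat a$ vanishes to order at least $N$, where $N\ge\eta^{-j}$ for all $j$. Here and below $j$ denotes a standard integer. We have $|z^0|>\delta r$, since otherwise $\xi=0$ would do. Put $\rho=\eta r$.

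Let $\cP$ be the ring of polynomials over $\C$ in $z$ and in symbols for the derivatives $\partial^\alpha F$. Each $P\in\cP$ defines a holomorphic function on $U_r$ with finite values. Replacing $F$ by $\hat a$, it also defines a series $\hat P\in\C[[z]]$. The two agree to order at least $N/2$.

\subsection{Weights and flows}

The finite elements of ${}^*\C$ form a valuation ring with residue field $\C$. The valuation $\mathrm v(a)$ is the class of $-\log|a|$ in $\mathcal G={}^*\R/\{\mbox{finite numbers}\}$. A \emph{weight} is a homomorphism $\mu:\mathcal G\to{}^*\R$, written $\mu(a)=\mu(\mathrm v(a))$, such that
\[
\mu(r)=1,\qquad0<\mu(a)\le3\,\frac{\log|a|}{\log r}\quad\mbox{for infinitesimal }a\ne0.
\]
A $\mathbb Q$-linear section of ${}^*\R\to\mathcal G$ whose range contains $\log r$ gives a weight
\begin{equation}\label{mu0}
\mu_0(a)=(\log|a|+\mbox{finite})/\log r.
\end{equation}

Fix a weight $\mu$. Let
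\[
T=\{t\in{}^*\C:\ \Re t+\tfrac12\min(|\Im t|,1)<\theta\eta\},
\]
where the standard number $\theta\in(0,1/2]$ will be halved finitely many times. Let $\fo$ be the set of internal holomorphic functions $u$ on $T$ such that $|u|+|u'|$ is everywhere infinitesimal. Then $\C+\fo$ is a local ring, and it is henselian by the implicit function theorem.

Put $[a](t)=ae^{\mu(a)t}$ and $[0]=0$. Since $\log r$ is infinite, $[a]\in a+\fo$ for every finite $a$. We say that $u$ \emph{represents} $a$ if $u\in[a](1+\fo)$. This notion respects products and quotients. Dividing by $[a+b]$, we also see that
\begin{equation}\label{sum}
\mbox{if $u,u_1$ represent $a,b$ and $a/(a+b)$ is finite, then $u+u_1$ represents $a+b$.}
\end{equation}
A \emph{flow} on a field $K$, $\C\subset K\subset{}^*\C$, is a $\C$-algebra homomorphism $\iota$ from $K$ to the internal holomorphic functions on $T$ such that $\iota(a)$ represents $a$ and $\iota(a)(0)=a$.

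\begin{lemma}\label{extend}
A flow on $K$ extends to every subfield of ${}^*\C$ which contains $K$ and has countable transcendence degree over $\C$.
\end{lemma}

\begin{proof}
We first extend $\iota$ to the algebraic closure of $K$. By Zorn's lemma, assume that $\iota$ has no proper algebraic extension. On the valuation ring of $K$, $\iota$ is a local homomorphism into $\C+\fo$. It therefore extends to the henselization, and by uniqueness the extension still satisfies $\iota(a)(0)=a$. Every element of the henselized field is an element of $K$ times a unit, so the extension is a flow. Hence $K$ is henselian.

Next suppose that $b^l\in K$, with $l$ prime and $\mathrm v(b)\notin\mathrm v(K)$. Let $\iota(b)$ be the $l$-th root of $\iota(b^l)$ which equals $b$ at $0$. The non-zero terms of a sum $\sum_{i<l}c_ib^i$, $c_i\in K$, have distinct valuations. So (\ref{sum}) shows that we obtain a flow on $K(b)$, which is impossible. Hence $\mathrm v(K)$ is divisible. A henselian field with residue field $\C$ and divisible value group is algebraically closed.

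It remains to adjoin one element $b\notin K$ to an algebraically closed $K$. The value group of $K(b)$ is countable. Choose $c_i\in K$ such that $\mathrm v(b-c_i)$ is non-decreasing and cofinal in $\mathrm v(b-K)$. By (\ref{sum}), the function $u=\iota(c_i)+[b-c_i]$ has the property that $u-\iota(c)$ represents $b-c$ for $c=c_1,\dots,c_i$. By countable saturation, one function $u$ with $u(0)=b$ has this property for all the $c_i$. By (\ref{sum}), it then has it for all $c\in K$. Every polynomial over $K$ splits, so $\iota(b)=u$ defines a flow on $K(b)$.
\end{proof}

If a flow is defined on the coordinates of $z^0$, then $\gamma:=\iota(z^0)$ has the form $\gamma(t)=e^t(z^0+ru(t))$, with $u\in\fo^d$ and $u(0)=0$. From (\ref{rot}) and the shape of $T$ we obtain, for $t\in T$ and infinitesimal $t_0\ge0$,
\begin{equation}\label{depth}
\gamma(t-t_0)\in U_r,\qquad\operatorname{dist}(\gamma(t-t_0),\partial U_r)\ge cr\big(\eta+t_0+\min(|t|,1)\big).
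\end{equation}

\subsection{Passing to smaller scales}

Let $\tau>0$ be infinitesimal. A number $a$ is \emph{$\tau$-small} if $|a|\le\tau^j$ for all $j$. A function $u$ on $T$ is \emph{$\tau$-small} if $|u|+|u'|\le|[\tau]|^j$ for all $j$. A function which represents a $\tau$-small number is $\tau$-small. Adding a $\tau$-small function to a representative of a number which is not $\tau$-small gives another representative. Consider the following statement.
\begin{itemize}
\item[$H(\tau)$:] For every weight there is a flow $\iota$, defined on all the values $P(z^0)$, such that $P\circ\gamma-\iota(P(z^0))$ is $\tau$-small for every $P\in\cP$, where $\gamma=\iota(z^0)$.
\end{itemize}

\begin{lemma}\label{descend}
$H(r)$ holds. If $H(\tau)$ holds, $\tau\le r$ and $\rho$ is $\tau$-small, then $H(\tau')$ holds for a $\tau$-small number of the form $\tau'=\rho+|G(z^0)|$ with $G\in\cP$.
\end{lemma}

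\begin{proof}
For $H(r)$, extend the trivial flow on $\C$ by Lemma \ref{extend}. The Taylor polynomials of $P$ at $0$ of standard degree have standard coefficients, so they commute with $\iota$. Taylor's formula then gives $H(r)$.

For the second assertion, note that $\rho$ is $r$-small, so $\rho\ge\eta^2$. Hence $\mu(\tau)\le\mu(\rho)\le\log(1/\rho)$, and $\log(1/\rho)/(N\eta^2)$ is infinitesimal. Consider the prime ideal
\[
\fp=\{P\in\cP: P(z^0)\mbox{ is $\tau$-small}\}.
\]
Choose $g=(g_1,\dots,g_l)$ in $\fp$, with $l\ge0$ maximal, such that some $l\times l$ minor $J$ of its Jacobian matrix is not in $\fp$. We may assume $J=\det\partial g/\partial(z_1,\dots,z_l)$. By maximality, the derivations
\[
X_iP=\det\partial(g,P)/\partial(z_1,\dots,z_l,z_i),\qquad l<i\le d,
\]
preserve $\fp$. Put $\tau'=\rho+\max_i|g_i(z^0)|$ and $t_0=\sqrt{\tau'}$; both are $\tau$-small. (If $l=0$, then $J=1$ and $\tau'=\rho$.) Fix a weight, and let $\gamma$ be the curve given by $H(\tau)$.

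\emph{Step 1: A curve in $\{g=0\}$.} The function $g\circ\gamma$ is $\tau$-small, while $|J\circ\gamma|\ge|[\tau]|^{j}$ for some $j$. Since $|g(z^0)|\le Ct_0^2$, we also have $|g(\gamma(t-t_0))|\le\tau^j(t_0+\min(|t|,1))$ for all $j$. By (\ref{depth}), there is room to apply the implicit function theorem in the first $l$ variables at $\gamma(t-t_0)$. It gives a holomorphic curve $y:T\to U_r$ such that
\[
g\circ y=0,\qquad y-\gamma(\cdot-t_0)\mbox{ is $\tau$-small},\qquad|y^0-z^0|\le t_0,\quad\mbox{where }y^0:=y(0).
\]
If $P\in\fp$, then $P\circ y$ is $\tau$-small. If $P\notin\fp$, then $P\circ y$ represents $P(y^0)$, because $\mu(\tau)t_0$ is infinitesimal.

\emph{Step 2: $P\circ y$ is $\rho$-small for $P\in\fp$.} Let $\fa\subset\C[[z]]$ be the ideal generated by all $\hat P$ with $P\in\fp$. It contains $\hat g$ and is invariant under the $\hat X_i$. In characteristic zero, the same is true of each minimal prime $\mathfrak q$ over $\fa$. If $\hat J\notin\mathfrak q$, this invariance says that the Jacobian matrix of $\mathfrak q$ has rank $l$ modulo $\mathfrak q$. By the Jacobian criterion for formal power series \cite[\S30]{Ma}, $\mathfrak q$ has height $l$, so it is minimal over $(\hat g)$. The ring $\C[[z]][1/\hat J]/(\hat g)$ is regular, hence a finite product of domains. The image of $\fa$ in each factor is therefore zero or the whole factor. Consequently, for some $j$,
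\begin{equation}\label{idem}
\hat J^{\,j}\fa\subset\fa^2+(\hat g).
\end{equation}
Let $\mathbf P$ be a finite list of elements of $\fp$ which contains the given $P$ and whose series generate $\fa$. Truncate the coefficient series in (\ref{idem}) at order $N/2$. This gives
\[
|J|^j|\mathbf P|\le C_*\big(|\mathbf P|^2+|g|+|z|^{N/2}\big)
\]
in some internal neighborhood of $0$, with some $C_*\in{}^*\R$. We need no control of that neighborhood or of $C_*$.

Along $y$ we have $g=0$, $|y(t)|\le Cre^{\Re t}$ and $|\mathbf P|\le|[\tau]|\,|J|^j$. So the term $|\mathbf P|^2$ is absorbed as $\Re t\to-\infty$ in ${}^*\R$. It follows that $e^{-Nt/3}P(y(t))$ is bounded in the half-plane $\Re t\le-1/2$. As $|P\circ y|\le1$ in $T$, the Phragm\'en--Lindel\"of principle gives $|P(y(t))|\le e^{N\Re t/6}$ for $\Re t\le-1$.

Now halve $\theta$. For each point $t$ of the new domain, the old domain contains the right-angled sector with vertex $t+\theta\eta$ which opens symmetrically to the left. In that sector, the set $\{\Re t\le-1\}$ has harmonic measure at least $c\eta^2$ at $t$. So
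\[
|P(y(t))|\le\exp\big(-cN\eta^2(1+|\Re t|)\big)\le|[\rho](t)|^j\quad\mbox{for all }j.
\]
After halving $\theta$ again, Cauchy's estimate on discs of radius $c\rho$ gives the same bounds for the derivative.

\emph{Step 3: A flow which follows $y$.} Choose $Q_1,Q_2,\ldots\in\cP$ whose classes form a transcendence basis of $\cP/\fp$ over $\C$, and let $\cP_0=\C[Q_1,Q_2,\dots]$. Then $\cP_0\cap\fp=0$. By Step 1, the assignment $Q(y^0)\mapsto Q\circ y$, $Q\in\cP_0$, defines a flow on the field generated by the $Q_i(y^0)$. By Lemma \ref{extend}, it extends to a flow $\tilde\iota$ defined on all the values $P(y^0)$ and $P(z^0)$. We claim that
\begin{equation}\label{follow}
P\circ y-\tilde\iota(P(y^0))\ \mbox{ is $\rho$-small for every }P\in\cP.
\end{equation}
Let $S\ne0$ be a polynomial over $\cP_0$ of least degree with $S(P)\in\fp$. Then $S'(P)\notin\fp$. Evaluating the coefficients of $S$ at $y(t)$ gives a polynomial $S_t$. Put $A=P\circ y$ and $B=\tilde\iota(P(y^0))$. By Step 2, both $S_t(A)=S(P)\circ y$ and $S_t(B)=\tilde\iota(S(P)(y^0))$ are $\rho$-small. Moreover $|S_t'(A)|\ge|[\tau]|^j$ for some $j$, and
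\[
S_t(B)-S_t(A)=(B-A)\big(S_t'(A)+O(|B-A|)\big).
\]
So wherever $|B-A|\le|[\tau]|^{j+1}$, it is in fact smaller than every standard power of $|[\rho]|$. Since $A(0)=B(0)$ and $T$ is connected, this happens everywhere in $T$. Cauchy's estimate, with $\theta$ halved, gives (\ref{follow}).

\emph{Step 4: Conclusion.} Let $\tilde\gamma=\tilde\iota(z^0)$. By (\ref{follow}), $\tilde\gamma-y$ differs from $\tilde\iota(z^0-y^0)$ by a $\rho$-small function. It is therefore $O(|[t_0]|)$. Expand $P(\tilde\gamma(t))$ about $y(t)$, and $P(z^0)$ about $y^0$, to order $j$ in the convex set $U_r$. By (\ref{follow}), $\tilde\iota$ maps the second Taylor sum to the first, up to a $\rho$-small function. The first remainder and the image under $\tilde\iota$ of the second are $O(|[t_0]|^{j-1})$, together with their derivatives. As $j$ is arbitrary, $H(\tau')$ holds.
\end{proof}

\subsection{End of the proof}

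Starting from $\tau_1=r$, Lemma \ref{descend} produces scales $\tau_2,\tau_3,\dots$ for as long as $\rho$ is small with respect to the last one. We show that this process stops.

Suppose that $\rho$ is $\tau_i$-small for $i=1,\dots,d+1$. Then $\mathrm v(\tau_i)=\mathrm v(G_i(z^0))$ with $G_i\in\cP$, where $G_1$ is a coordinate. For each weight $\mu$, the statement $H(\tau_{d+1})$ gives a vector $\xi=\gamma'(0)$ with
\begin{equation}\label{logder}
\xi\cdot\nabla G_i(z^0)/G_i(z^0)=\mu(\tau_i)+\mbox{infinitesimal},\qquad1\le i\le d+1.
\end{equation}
For $1\le l\le d$, let $\pi_l$ be a $\mathbb Q$-linear projection of $\mathcal G$ which fixes $\mathrm v(\tau_i)$ for $i>l$ and whose kernel is the convex subgroup generated by $\mathrm v(\tau_l)$. Then $\mu_l=\mu_0+\mu_0\circ\pi_l$ is a weight. The ratio $\mu_l(\tau_i)/\mu_0(\tau_i)$ equals $1$ for $i\le l$ and $2$ for $i>l$.

Divide (\ref{logder}) by $\mu_0(\tau_i)$, and take $\mu=\mu_0,\dots,\mu_d$. The right sides form a matrix infinitely close to an invertible standard $(d+1)\times(d+1)$ matrix. The left sides form a matrix of rank at most $d$. This is a contradiction.

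Hence $H(\tau)$ holds for some $\tau$ such that $\rho\ge\tau^j$ for some $j$. Take the weight $\mu_0$ and $\xi=\gamma'(0)$. Then $(\xi-z^0)/r$ is infinitesimal. For $P=\partial^\alpha F$ we have
\[
\xi\cdot\nabla P(z^0)=\big(\mu_0(P(z^0))+\mbox{infinitesimal}\big)P(z^0)+O(\rho^{m+2}),
\]
where the first term is zero if $P(z^0)=0$. If $|P(z^0)|\ge\rho^{m+2}$, then by (\ref{mu0}) the bracket is at most $(m+3)(1+\log(1/\eta))$ in modulus. Otherwise the first term is $O(\rho^{m+2}\log(1/\rho))$. In both cases $\xi$ satisfies the conclusion of Lemma \ref{radial} at $z^0$, contrary to the choice of $z^0$. \hfill$\Box$

\end{document}
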